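\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newenvironment{remark}[1][Remark]{\begin{trivlist}\item[\hskip\labelsep{\bfseries #1}]}{\end{trivlist}}
\newenvironment{notations}[1][Notations]{\begin{trivlist}\item[\hskip\labelsep{\bfseries #1}]}{\end{trivlist}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S^1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\title[Singularities of embedded curves]{Classification of embedded singularities of the area preserving curve shortening flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the singularities that a closed curve can develop under the area preserving curve shortening flow while it is still embedded. Each of them is a cusp whose two branches are smooth and have contact of finite even order $2k$. The curvature is asymptotic to an explicit multiple of $(T-t)^{-2k/(2k+1)}$, and the blowup at the tip is a grim reaper. Every $k\geq1$ occurs, but the initial curves that produce such singularities form a meagre set. We also obtain embedded solutions of the free boundary problem with a boundary singularity of each order.
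\end{abstract}

\maketitle

\section{Introduction}
M.~Gage \cite{Gage} proposed to decrease the length of a closed plane curve as fast as possible while keeping the enclosed area fixed. For curves $\gamma:\Sph\times[0,T)\to\R^2$ of index one, this area preserving curve shortening flow (APCSF) is
\begin{align}\label{flow}
\partial_t\gamma=(\kappa-h)\nu,\qquad h(t)=\frac{2\pi}{L(t)}.
\end{align}
Here $L$ is the length, $\nu$ is the unit tangent $\tau$ rotated by $+\frac\pi2$, and $\kappa$ is the curvature. Gage showed that convex curves converge to circles, and G.~Huisken \cite{Huisken87} extended this to convex hypersurfaces.

For the flow without the term $h$, M.~Grayson \cite{Grayson} proved that convexity is not needed: an embedded curve has no singularity until it shrinks to a point. S.~Angenent \cite{Angenent91} and J.~Oaks \cite{Oaks} generalized this to a large class of local flows that do not depend on the orientation of the curve. For a given $h>0$ this symmetry fails, and two arcs that face each other from the outside are pushed together. Indeed, U.~F.~Mayer and G.~Simonett \cite{MS} showed that the APCSF can create self-intersections. Mayer \cite{Mayer} observed numerically a self-intersection followed by a singularity, and conjectured that not all embedded initial curves have global solutions.

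F.~Dittberner \cite{Dittberner} excluded both events for embedded curves on which every subarc has total curvature at least $-\pi$. L.~Gao and S.~Pan \cite{GaoPan} obtained global solutions for centrosymmetric star-shaped curves. By a theorem of T.~Nagasawa and K.~Nakamura \cite{NN}, every global solution of index one converges to a circle. Criteria for singularities of curves with self-intersections are due to J.~Escher and K.~Ito \cite{EscherIto}; see also \cite{WangKong,YeWang}.

E.~M\"ader-Baumdicker \cite{MB15,MB18} studied the APCSF for arcs that meet a convex support curve perpendicularly from the outside. In \cite{MB18} she found a criterion for singularities in finite time, proved that they are of type II, and identified the blowup of convex solutions as a grim reaper or half of one. She also conjectured that an arc can stay embedded and yet become singular at the boundary. This leads to the following questions.
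\begin{itemize}
\item Which singularities are compatible with embeddedness?
\item How fast does the curvature grow, and what is the final curve?
\item Which of the possible singularities occur?
\item Do they survive a perturbation of the initial curve?
\end{itemize}

We call a solution \emph{embedded} if $\gamma_t=\gamma(\cdot,t)$ is embedded for all $t<T$, where $T$ is the maximal time of existence. We put $L_T=\lim_{t\to T}L(t)$. A point of the plane is \emph{singular} if the curvature is unbounded in each of its neighborhoods. The sign $\sim$ means that the quotient of the two sides tends to $1$ as $t\to T$.

\begin{theorem}\label{main}
Let $\gamma$ be an embedded solution of \eqref{flow} with $T<\infty$. The set of singular points is finite and not empty. For each singular point there are an integer $k\geq1$, numbers $c,r>0$ and Euclidean coordinates centered at the point with the following properties.
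\begin{enumerate}
\item For $t$ close to $T$, the set $\gamma_t\cap[-r,r]^2$ consists of two graphs $f_-<f_+$ over $(-d(t),r]$, joined at a tip over $-d(t)$. The functions $f_\pm$ converge in $C^\infty([0,r])$ to functions $F_\pm$, and
\[
F_+(x)-F_-(x)=cx^{2k}+O(x^{2k+1}).
\]
If $k=1$, then $c\leq2\pi/L_T$.
\item The position of the tip and the curvature satisfy
\begin{align*}
d(t)&\sim\Big(\frac{(2k+1)\pi}{c}\,(T-t)\Big)^{\frac1{2k+1}},\\
\max_{\gamma_t\cap[-r,r]^2}|\kappa|&\sim\Big(\frac{\pi}{c\,(2k+1)^{2k}}\Big)^{\frac1{2k+1}}(T-t)^{-\frac{2k}{2k+1}}.
\end{align*}
\item Move the tip to the origin and dilate by this maximal curvature. As $t\to T$, the resulting curves converge locally smoothly to the grim reaper $x=-\log\cos y$.
\end{enumerate}
\end{theorem}

We call $2k$ the \emph{order} of the singular point. No symmetry or convexity is assumed. In particular the singularity is always of type II, and there is a slowest possible rate.

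\begin{corollary}\label{gap}
Every embedded solution with $T<\infty$ satisfies
\[
\liminf_{t\to T}\,(T-t)^{2/3}\max_{\gamma_t}|\kappa|\geq(L_T/18)^{1/3}.
\]
\end{corollary}

The list in Theorem~\ref{main} cannot be shortened.

\begin{theorem}\label{exist}
For each $k\geq1$ there is an embedded solution with $T<\infty$ that is symmetric about a line and has exactly one singular point, of order $2k$. The constant in Corollary~\ref{gap} is optimal.
\end{theorem}

So embeddedness does not prevent singularities of the APCSF, and Mayer's conjecture holds. For generic curves, however, the analog of Grayson's theorem is true.

\begin{theorem}\label{generic}
In the space of smooth embedded closed curves with the $C^\infty$ topology, the initial curves of embedded solutions with $T<\infty$ form a meagre set. Every other embedded curve either converges to a circle or meets itself while the solution is still smooth.
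\end{theorem}

Finally we return to the free boundary problem. Let $d_\Sigma$ be the minimum width of the support curve $\Sigma$.

\begin{theorem}\label{free}
Let $\Sigma$ be a line or a smooth convex closed curve that contains a segment. For each $k\geq1$ there is a solution of the APCSF with Neumann free boundary on $\Sigma$ that stays embedded, stays outside of $\Sigma$ apart from its endpoints, and becomes singular at one endpoint at a finite time $T$. Its maximal curvature is asymptotic to a positive multiple of $(T-t)^{-2k/(2k+1)}$, and its blowup is half a grim reaper. If $\Sigma$ is closed, the initial length can be taken less than $d_\Sigma$.
\end{theorem}

\begin{remark}
\begin{enumerate}
\item Theorem~\ref{free} establishes the phenomenon conjectured in \cite{MB18}. It does not treat the particular curve in Example Two of that paper, which crosses $\Sigma$.
\item The proof of Theorem~\ref{main} uses only that $h$ is smooth, nonnegative and bounded, that $L$ is bounded below, and that the curvature is unbounded. With $\sup h$ in place of $2\pi/L_T$ it applies to other forcing terms, for example constant ones.
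\item The closest results on rates are those of S.~Angenent and J.~Vel\'azquez. They found a doubly logarithmic correction to the type I rate for symmetric collapsing loops under curve shortening \cite{AV95}. They also constructed degenerate neckpinches of the mean curvature flow with rates $(T-t)^{-1+1/m}$ \cite{AV97}, and we use their topological shooting method for Theorem~\ref{exist}.
\item S.~Angenent, N.~Sesum and Q.~Sun \cite{ASS} used holomorphic extension to show that two arcs cannot collapse onto each other under curve shortening. Their argument concerns a homogeneous equation for the difference of two graphs. In our case this equation has a source term, and we have to exclude contact of infinite order at the singular point itself.
\end{enumerate}
\end{remark}

The paper is organized as follows. In Section~\ref{sec2} we show that near a singular point the curve bounds a thin finger of the exterior domain, whose tip moves faster than the parabolic scale. In Section~\ref{sec3} we use this speed to prove that the two sides are smooth up to time $T$ and have finite order of contact. Section~\ref{sec4} treats the tip and completes the proof of Theorem~\ref{main}. The examples are constructed in Section~\ref{sec5}. Theorems~\ref{generic} and~\ref{free} are proved in Sections~\ref{sec6} and~\ref{sec7}.

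\section{The curve near a singular point}\label{sec2}

\begin{notations}
In this section $\gamma$ is a possibly immersed solution of \eqref{flow} with index one, positive oriented area and $T<\infty$. Its curvature is then unbounded, see \cite{EscherIto,Dittberner}. The length is nonincreasing and is bounded below by the isoperimetric inequality, so $0<h\leq h_T:=2\pi/L_T$. We write
\[
\sigma=T-t,\qquad \Box=\partial_t-\partial_s^2,
\]
where $s$ is arclength. The constant $C$ may change from line to line. For the tangent angle $\vartheta$ and for a smooth function $\varphi$ of position and time we have
\begin{align}\label{box}
\Box\vartheta=0,\qquad \Box\big(\varphi(\gamma,t)\big)=\varphi_t-D^2\varphi(\tau,\tau)-h\langle D\varphi,\nu\rangle.
\end{align}
If a part of the curve is a graph $y=f(x,t)$ and $\theta=\arctan f_x$, then
\begin{align}\label{graph}
f_t=\theta_x\mp\frac h{\cos\theta},\qquad \theta_t=\cos^2\theta\,\theta_{xx}\mp h\sin\theta\,\theta_x.
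\end{align}
The upper sign applies if the curve runs from left to right.

Let $P_R(x,t)=[x-R,x+R]\times[t-R^2,t]$ with $R\leq1$. The interior H\"older and $L^p$ estimates \cite{Lieberman}, applied to \eqref{graph} and its $x$-derivatives, give
\begin{align}\label{interior}
|\theta|\leq\delta\leq1\text{ on }P_R(x,t)\quad\Longrightarrow\quad|\partial_x^j\theta(x,t)|\leq C_j\delta R^{-j}.
\end{align}
The constants depend on $h$ only through an upper bound. The cylinder may be cut off at time $0$ if the initial values satisfy bounds of the same form.
\end{notations}

\begin{definition}
A \emph{fold of direction} $e\in\Sph$ is a critical point of $\langle\gamma_t,e\rangle$.
\end{definition}

\begin{lemma}\label{basic}
\begin{enumerate}
\item For each $e$ and for $t$ close to $T$, the folds of direction $e$ are nondegenerate and move along finitely many smooth paths $P(t)$. We have $\frac d{dt}\langle P,e\rangle\geq-h_T$ at a local minimum and $\frac d{dt}\langle P,e\rangle\leq h_T$ at a local maximum.
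\item The integral $\int|\kappa|\,ds$ is bounded. The length of $\gamma_t$ in any disc of radius $R$ is at most $CR$.
\item The function $\dist^2(z,\gamma_t)+Ct$ is nondecreasing, with one constant $C$ for all $z$ in a bounded set.
\item The curves converge in Hausdorff distance to a set $\Gamma$. It is the image of a closed curve with constant positive speed whose derivative has bounded variation.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $v=\langle\tau,e\rangle$ solves $\Box v=\kappa^2v$. By the Sturmian theorem \cite{Angenent88}, its number of zeros is finite for $t>0$, does not increase, and drops whenever there is a multiple zero. This gives the paths in (1). The inequalities follow from \eqref{box}.

The integral of the number of folds over a half circle of directions is $\int|\kappa|\,ds$, which is therefore nonincreasing. A line perpendicular to $e$ meets the curve at most as often as there are folds of direction $e$. Crofton's formula now gives (2).

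The curves stay in a bounded set, because $\max|\gamma|$ grows at rate at most $h_T$. So (3) follows from $\Box|\gamma-z|^2\geq-2-2h|\gamma-z|$. By (3) the distance functions converge. For the rest of (4), parametrize with constant speed and apply (2) and Helly's theorem.
\end{proof}

For the rest of this section we fix $z\in\Gamma$. We assume that, in some neighborhood of $z$, the curves $\gamma_t$ have no self-intersections for $t$ close to $T$. The next lemma is the usual application of Huisken's monotonicity formula \cite{Huisken90}, in the form of \cite{Ilmanen}.

\begin{lemma}\label{tangent}
There are an integer $m\geq1$ and positively oriented coordinates centered at $z$ with the following property. Every sequence $r_i\to0$ has a subsequence along which, for almost every $t<0$, the curves $r_i^{-1}\gamma_{T+r_i^2t}$ converge in $C^1_{loc}$ to the $x$-axis with multiplicity $m$. Moreover, the points $(x,y)\in\gamma_t$ satisfy
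\begin{align}\label{cone}
|y|=o(|x|+\sqrt\sigma)\qquad\text{as }(x,y,t)\to(0,0,T).
\end{align}
\end{lemma}

\begin{proof}
Let $z=0$, $\Phi=(4\pi\sigma)^{-1/2}e^{-|\gamma|^2/4\sigma}$ and $S=\kappa+\langle\gamma,\nu\rangle/2\sigma$. Then
\[
\frac d{dt}\int\Phi\,ds=\int(hS-S^2)\Phi\,ds\leq-\frac12\int S^2\Phi\,ds+\frac{h_T^2}2\int\Phi\,ds.
\]
Hence $\int\Phi\,ds$ has a limit $m$, and $\iint S^2\Phi<\infty$. Along a subsequence of the rescaled flows we get $\int S^2\Phi\,ds\to0$ for almost every $t<0$.

Fix such a $t$. The length and the $L^2$ norm of the curvature are locally bounded, so subsequences converge in $C^1_{loc}$ to finitely many complete solutions of $S=0$. Such a solution is bounded or is a line through $0$ \cite{AL}. Bounded ones do not occur, since the total length tends to infinity while the length in each disc stays bounded. The lines coincide because the curves are embedded near $z$. Their number is $m$, and $m\geq1$ by Lemma~\ref{basic}(3).

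By Lemma~\ref{basic}(4), $\Gamma$ has a one-sided tangent at $0$. We take it as $e_1$. For each $R>0$, Lemma~\ref{basic}(3) shows that $Re_1$ has distance at most $\sqrt{C|t|}$ from the limit line. So this line is the $x$-axis.

If \eqref{cone} failed along a sequence, we would rescale by $r_i=|x_i|+|y_i|+\sqrt{\sigma_i}$. We would obtain a limit point off the axis at some time $t_*\leq0$. This contradicts Lemma~\ref{basic}(3) at times of convergence slightly before $t_*$.
\end{proof}

\begin{proposition}\label{structure}
After a rotation by $\pi$, if necessary, there is a square $Q=[-r,r]^2$ such that one of the following holds for all $t$ close to $T$.
\begin{enumerate}
\item[(a)] $\gamma_t\cap Q$ consists of one or two graphs over $[-r,r]$. Their slopes tend to $0$ as $(x,t)\to(0,T)$, and $z$ is not singular.
\item[(b)] $\gamma_t\cap Q$ consists of two graphs $f_-<f_+$ over $(-d(t),r]$, joined at a tip. The function $d$ decreases strictly to $0$, we have $d/\sqrt\sigma\to\infty$, and $z$ is singular.
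\end{enumerate}
If there are two graphs, the upper one runs from left to right and the lower one from right to left. Their difference $u=f_+-f_-$ satisfies
\begin{align}\label{mingap}
\min_{|x|\leq4\sqrt\sigma}u(x,t)\leq C\sigma.
\end{align}
In case (b) we call the arc $\gamma_t\cap Q\cap\{x\leq0\}$ the \emph{finger}. Along it, $\vartheta$ differs uniformly by $o(1)$ from a nonincreasing function with values in $[0,\pi]$. For each $\eps>0$, the angles $\theta_\pm=\arctan\partial_xf_\pm$ tend to $0$ as $(x,t)\to(0,T)$ within $\{x\geq-(1-\eps)d(t)\}$.
\end{proposition}

\begin{proof}
\emph{Step 1: folds.} Fix $e$ with $\langle e,e_1\rangle>0$. By \eqref{cone}, the points $P\in\gamma_t$ near the origin satisfy $|P|\leq C(|\langle P,e\rangle|+\sqrt\sigma)$. Along a path of folds, $\langle P,e\rangle$ converges by Lemma~\ref{basic}(1). So each path either stays away from the origin or converges to it. In the second case we call it incoming.

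An incoming minimum has $\langle P,e\rangle\leq h_T\sigma$. Suppose that $\langle P(t_i),e\rangle\geq-K\sqrt{\sigma_i}$ for some $K$ and some $t_i\to T$. Then $|P(t)|\leq C\sqrt{\sigma_i}$ on all of $[t_i,T)$. The tangent at $P$ has a fixed direction that is not horizontal, so this contradicts Lemma~\ref{tangent} with $r_i=\sqrt{\sigma_i}$. Hence $x/\sqrt\sigma\to-\infty$ along incoming minima. In the same way, $x/\sqrt\sigma\to+\infty$ along incoming maxima.

\emph{Step 2: sheets.} Choose $Q$ so small that, for $t$ close to $T$, the curve avoids the top and bottom of $Q$ and all folds of direction $e_1$ in $Q$ are incoming. These folds cut $\gamma_t\cap Q$ into graphs, which we call sheets. The left end of a sheet is a minimum or lies on $\partial Q$. The right end is a maximum or lies on $\partial Q$. By Step 1, for any $K$, each sheet is eventually defined on $|x|\leq K\sqrt\sigma$. So there are exactly $m$ sheets.

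Apply Step 1 with $e=(\sin\alpha,\pm\cos\alpha)$ for small $\alpha>0$. Eventually the slopes do not take the values $\pm\tan\alpha$ on $|x|\leq K\sqrt\sigma$. They are small along a sequence of times, so they tend to $0$ uniformly there. By \eqref{interior} the second derivatives are $o(\sigma^{-1/2})$ there.

\emph{Step 3: the distance of two sheets.} We compare the distance of two sheets with a subsolution, as is customary in arguments on multiplicity (compare \cite{BK}). Let $u>0$ be the difference of two consecutive sheets. On $|x|\leq4\sqrt\sigma$ it solves
\[
u_t=au_{xx}+bu_x+g,\qquad a\to1,\quad b=o(\sigma^{-1/2}).
\]
If the sheets run in the same direction, the forcing terms can be absorbed in $bu_x$, and $g=0$. If they run in opposite directions, then $g=\pm h(\sec\theta_++\sec\theta_-)$. Thus $g\geq-3h_T$, and $g\geq0$ unless the directions are as in the statement.

The function $\varphi=\sigma^{1/4}(16-x^2/\sigma)$ vanishes at $|x|=4\sqrt\sigma$. For $t$ close to $T$ it satisfies
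\[
\varphi_t-a\varphi_{xx}-b\varphi_x\leq(-4+2+o(1))\sigma^{-3/4}\leq-\sigma^{-3/4}.
\]
Let $\mu$ be the minimum of $u$ on $|x|\leq4\sqrt{\sigma_1}$ at such a time $t_1=T-\sigma_1$. If $g\geq0$, or if $\mu\geq48h_T\sigma_1$, the maximum principle gives $u\geq\frac1{16}\mu\sigma_1^{-1/4}\varphi$ for $t\geq t_1$. This is impossible, because $u(0,t)=o(\sqrt\sigma)$. We have proved the claim on the directions and \eqref{mingap}. It follows that $m\leq2$, since a middle sheet would have to run in both directions.

\emph{Step 4: conclusion.} Each fold of direction $e_1$ in $Q$ joins two sheets. If there were two such folds, the whole curve would shrink to the origin, contrary to $L_T>0$. So there is at most one, and we may assume that it is a minimum. There $\nu=-e_1$ and $\kappa<0$, so $-d'=|\kappa|+h>0$.

Consider again any $e$ with $\langle e,e_1\rangle>0$, and a small disc about the origin in which all folds of direction $e$ are incoming. A sheet has no such fold in the part $x\geq0$ of the disc. Indeed, it would be a maximum, and to the right of it $\langle\gamma,e\rangle$ would decrease from the value $o(1)$ until the sheet leaves the disc. This contradicts \eqref{cone}. So the slopes tend to $0$ for $x\geq0$. If there is no tip, the same holds for $x\leq0$, and \eqref{interior} gives (a).

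Suppose that there is a tip. Along the finger, $\vartheta$ goes from $\pi+o(1)$ to $o(1)$. The length of the finger tends to $0$, so $z$ is singular. All folds of direction $e$ on the finger are minima, so there is at most one. Hence, for each $\alpha\in(0,\pi)$ and $t$ close to $T$, the angle takes the value $\alpha$ exactly once and omits $\alpha\pm\pi$. This gives the monotonicity up to $o(1)$.

Finally, if $\theta_+>\alpha$ at some $x\in[-(1-\eps)d,0]$, then $\theta_+>\alpha$ on $(-d,x)$. So $f_+$ rises by at least $\eps d\tan\alpha$, contrary to \eqref{cone}. The lower sheet is treated in the same way.
\end{proof}

In case (b) and for small $R>0$, let $t(R)$ be the time at which $d=R$, and let $\sigma(R)=T-t(R)$.

\begin{lemma}\label{area}
In case (b) we have $A(t):=\int_{-d(t)}^0u\,dx\sim\pi\sigma$. As $R\to0$,
\begin{align}\label{rec}
(\pi+o(1))\,\sigma(R)\leq\int_{-R}^0u(x,t(2R))\,dx+o(\sigma(2R)).
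\end{align}
\end{lemma}

\begin{proof}
Let $\Theta=\theta_+-\theta_-$, and let $\ell$ be the length of the finger. The first variation of area gives $A'=\Theta(0,t)-\pi-h\ell=-\pi+o(1)$. Since $A\to0$, the first claim follows. On the finger we have $\Theta\geq-o(1)$. For $t(2R)\leq t<t(R)$ we therefore get
\[
\frac d{dt}\int_{-R}^0u\,dx\leq\Theta(0,t)-\Theta(-R,t)\leq o(1).
\]
Integration gives \eqref{rec}.
\end{proof}

\section{The order of contact is finite and even}\label{sec3}

In this section and the next, $\gamma$ is embedded and the origin is a singular point. The normal $\nu$ points into the enclosed region, so the gap between the two sheets lies outside the curve. We first improve the relation $d\gg\sqrt\sigma$ by a power.

\begin{lemma}\label{power}
We have $\sigma\leq Cd^{5/2}$.
\end{lemma}

\begin{proof}
For large $j$ let $R_j=2^{-j}$ and $y_j=\sigma(R_j)/R_j^3$. Let $K_j$ be the maximum of $|u_{xx}|$ on $|x|\leq R_j/2$ at time $t(R_j)$. Since $d$ is decreasing, we can apply \eqref{interior} with radius $d(t)/4$ and $\delta=o(1)$ at all points with $|x|\leq d(t)/2$. This gives $\partial_tu_{xx}=o(d^{-3})$ there. We integrate in time at fixed $x$ and obtain, for every $\eta>0$,
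\[
K_j\leq C_\eta+\eta\sum_{i<j}y_i.
\]
At time $t(R_j)$, by \eqref{mingap}, there is $x_*$ with $|x_*|\leq R_j/4$ and $u(x_*)\leq C\sigma(R_j)$. As $u(x_*\pm R_j/4)\geq0$, Taylor's formula gives $R_j|u_x(x_*)|\leq C(\sigma(R_j)+K_jR_j^2)$. Hence $u\leq C(\sigma(R_j)+K_jR_j^2)$ on $|x|\leq R_j/2$. Now \eqref{rec} yields
\[
y_{j+1}\leq CK_j+o(y_j)\leq C_\eta+C\eta\sum_{i\leq j}y_i.
\]
For small $\eta$ this implies $y_j\leq C2^{j/2}$.
\end{proof}

The next lemma says that any power gained over the parabolic scale yields smoothness.

\begin{lemma}\label{bootstrap}
Let $\theta$ solve \eqref{graph} near $\{x\}\times[t_0,t_1)$, where $t_1-t_0\leq1$. Let $0<\alpha<\frac12$, and assume that for all $j\geq1$
\[
|\partial_x^j\theta(x,t_0)|\leq M_j,\qquad|\partial_x^j\theta(x,t)|\leq M_j(t_1-t)^{-\alpha j}.
\]
Then each $\partial_x^j\theta(x,\cdot)$ is bounded in terms of $j$, $\alpha$, $\sup h$ and the numbers $M_i$.
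\end{lemma}

\begin{proof}
Suppose that $|\partial_x^j\theta|\leq C_j(t_1-t)^{-(\alpha j-\beta)_+}$ for all $j$ and some $\beta\geq0$. This holds for $\beta=0$. The derivative $\partial_t\partial_x^j\theta$ is a sum of products $\prod_i\partial_x^{j_i}\theta$ with bounded coefficients and $\sum j_i\leq j+2$. We have
\[
\sum_i(\alpha j_i-\beta)_+\leq2\alpha+(\alpha j-\beta)_+.
\]
Integration from $t_0$ shows that the assumed bounds hold with $\beta+\frac12-\alpha$ in place of $\beta$. For given $j$, finitely many repetitions give a uniform bound.
\end{proof}

We shrink $Q$ so that $|\theta_\pm|$ is small for $0\leq x\leq2r$ and $t$ close to $T$. For $0<\eps<1$ and $t_\eps$ close to $T$, put
\[
D_\eps=\{(x,t):-(1-\eps)d(t)\leq x\leq r,\ t_\eps\leq t<T\}.
\]

\begin{proposition}\label{smooth}
All derivatives $\partial_x^jf_\pm$ and $\partial_t\partial_x^jf_\pm$ are bounded on $D_\eps$. The sheets converge in $C^\infty([0,r])$ to functions $F_\pm$ with $F_\pm(0)=F_\pm'(0)=0$. Let $U=F_+-F_-$. If $U^{(j)}(0)=0$ for all $j<n$, then
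\begin{align}\label{taylor}
u(x,t)=\frac{U^{(n)}(0)}{n!}x^n+O(|x|^{n+1}+\sigma)\ \text{ on }D_\eps,\qquad\sigma\leq Cd^{n+1}.
\end{align}
\end{proposition}

\begin{proof}
Let $(x,t_1)\in D_\eps$. For $t_\eps\leq t<t_1$ we apply \eqref{interior} with radius $\eps d(t)/2$. By Lemma~\ref{power} we obtain $|\partial_x^j\theta_\pm(x,t)|\leq C_j(t_1-t)^{-2j/5}$. Lemma~\ref{bootstrap} and \eqref{graph} give the bounds, and hence the convergence. The expansion is Taylor's formula at $x=0$. Inserting it in \eqref{rec}, we find $\sigma(R)\leq CR^{n+1}+o(\sigma(2R))$. Iteration gives $\sigma(R)\leq CR^{n+1}$.
\end{proof}

To exclude that $U$ vanishes to infinite order we need an analytic form of \eqref{interior} that involves no derivatives of $h$. We prove it by the parameter trick of \cite{Angenent90}, localized as in \cite{EPS}.

\begin{lemma}\label{analytic}
There are $\delta_0,c_0>0$ such that every smooth solution of \eqref{graph} with $|\theta|\leq\delta_0$ on $P_R(x,t)$ and $Rh_T\leq1$ satisfies $|\partial_x^j\theta(x,t)|\leq j!\,(c_0R)^{-j}$ for all $j\geq0$.
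\end{lemma}

\begin{proof}
We scale the cylinder to $P_2(0,0)$. The coefficient $\mp h$ becomes a function $g(t)$ with $|g|\leq1$. Let $W$ be the complex Sobolev space $W^{2,1}_4$ on $P_1(0,0)$. It embeds in $C^0$, and the interior estimates give $\|\theta\|_W\leq C\delta_0$.

Choose a smooth $\chi$ that vanishes near the parabolic boundary of $P_1(0,0)$ and has $\chi(0,0)=1$. For small real $a$ put $v^a(x,t)=\theta(x+a\chi(x,t),t)$ and $J=1+a\chi_x$. Then $v=v^a$ solves
\[
v_t-v_{xx}=N(a,v):=\cos^2v\,J^{-1}(J^{-1}v_x)_x-v_{xx}+(g\sin v+a\chi_t)J^{-1}v_x.
\]
The map $N$ is holomorphic from a neighborhood of $0$ in $\mathbb C\times W$ to $L^4$. It satisfies $N(a,0)=0$ and $\|D_vN\|\leq C(|a|+\|v\|_W)$.

Let $\mathcal S:L^4\to W$ solve the inhomogeneous heat equation with zero parabolic boundary values. Fix a small $\delta>0$. If $|a|\leq\delta$ and $\|\theta\|_W\leq\delta$, then
\[
w\mapsto\mathcal S\big(N(a,\theta+w)-N(0,\theta)\big)
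\]
is a contraction of the ball $\|w\|_W\leq\delta$. Its fixed point depends holomorphically on $a$ and equals $v^a-\theta$ for real $a$ near $0$. Evaluating at $(0,0)$, we see that the germ of $a\mapsto\theta(a,0)$ extends holomorphically to $|a|<\delta$ with modulus at most $1$. Cauchy's inequalities finish the proof.
\end{proof}

\begin{proposition}\label{finite}
The function $U$ vanishes to finite order at $0$. Only finitely many points of $\Gamma$ have two sheets.
\end{proposition}

\begin{proof}
\emph{Step 1: two limit sheets never coincide.} By Lemma~\ref{analytic}, the limit sheets at any point of $\Gamma$ are analytic on $(-r,r)$ in case (a) and on $(0,r)$ in case (b), for small $r$. Let $Z$ be the set of points of $\Gamma$ that have two sheets whose limits coincide near the point. Then $Z$ is open in $\Gamma$, and it is closed by analyticity.

Suppose that $Z$ is not empty. Then $Z=\Gamma$, and $\Gamma$ is a compact connected one-dimensional manifold. The singular points are boundary points, so $\Gamma$ is a simple arc and $\R^2\setminus\Gamma$ is connected. Every point off $\Gamma$ then lies outside $\gamma_t$ for $t$ close to $T$. But the points of $Q$ above the upper sheet lie inside. Hence $Z$ is empty.

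\emph{Step 2: a Gevrey bound.} Assume that all derivatives of $U$ vanish at $0$. By \eqref{taylor}, $\sigma\leq C_nd^n$ for every $n$. So every negative power of $d$ is integrable in time. Let $\theta$ be one of $\theta_\pm$. Lemma~\ref{analytic} gives $|\partial_x^j\theta|\leq j!\,R(t)^{-j}$ on $[0,r]$, where $R(t)=c_0d(t)/2$.

Fix $\delta\in(0,1)$, a point $x\in[0,r]$ and a time $t_1$ close to $T$. Put $\lambda=R(t_1)/2$ and
\[
\|v\|=\sum_{j\geq0}\frac{\lambda^j|\partial_x^jv(x)|}{(j!)^{1+\delta}}.
\]
This seminorm is submultiplicative, and $\|\theta(t_1)\|\leq2$. For $t\geq t_1$ and $j\geq j(t):=e\,(2/R(t))^{1/\delta}$, the $j$-th term of $\|\theta(t)\|$ is at most $2^{-j}$. Therefore
\[
\|\theta_x\|+\|\theta_{xx}\|\leq\frac2{\lambda^2}\sum_jj^4\,\frac{\lambda^j|\partial_x^j\theta|}{(j!)^{1+\delta}}\leq\frac C{\lambda^2}\big(j(t)^4\|\theta\|+1\big).
\]
Note that $\lambda\geq R(t)/2$. As long as $\|\theta\|\leq3$, equation \eqref{graph} gives $\|\theta_t\|\leq C_\delta R(t)^{-2-4/\delta}$, with $C_\delta$ independent of $t_1$ and $x$. We choose $t_1$ so that the integral of the right side over $[t_1,T)$ is less than $1$. Then $\|\theta\|\leq3$ up to time $T$.

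The function $\Theta=\arctan F_+'-\arctan F_-'$ thus satisfies $|\Theta^{(j)}|\leq6(j!)^{1+\delta}\lambda^{-j}$ on $[0,r]$. All its derivatives vanish at $0$. Taylor's formula yields, for every $\delta\in(0,1)$,
\begin{align}\label{decay}
|\Theta(x)|\leq6\inf_j\,(j!)^\delta(x/\lambda)^j\leq C_\delta\exp\big(-x^{-1/\delta}/C_\delta\big).
\end{align}

\emph{Step 3: a sector.} For small $x>0$ we apply Lemma~\ref{analytic} with radius $x/2$ and let $t\to T$. This extends $\Theta$ to a bounded holomorphic function on a sector $\{|\arg\zeta|<\beta,\ 0<|\zeta|<r'\}$. The opening $\beta$ does not depend on $\delta$.

In the variable $\omega=\zeta^{-\pi/2\beta}$ we get a bounded holomorphic function on a right half plane. By \eqref{decay} with $\delta<2\beta/\pi$, it decays faster than every exponential on the real axis. By the Phragm\'en--Lindel\"of principle it vanishes. So $U=0$ near $0$, contrary to Step 1.

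Now at every point with two sheets the difference of the limit sheets has an isolated zero. These points form a closed and discrete subset of $\Gamma$, so there are finitely many.
\end{proof}

Since $U\geq0$, we can write $U=cx^n+O(x^{n+1})$ with $n\geq2$ and $c>0$.

\begin{proposition}\label{even}
The number $n$ is even, and $\pi\sigma\sim cd^{n+1}/(n+1)$. If $n=2$, then $c\leq h_T$.
\end{proposition}

\begin{proof}
By \eqref{taylor}, $0<u(-d/2,t)=c(-d/2)^n+O(d^{n+1})$. So $n$ is even. Integrating \eqref{taylor} over $[-(1-\eps)d,0]$ and using $A\sim\pi\sigma$, we get
\[
\liminf_{t\to T}\frac{\pi\sigma}{d^{n+1}}\geq\frac{c(1-\eps)^{n+1}}{n+1}
\]
for every $\eps$. The matching upper bound follows from \eqref{taylor} and \eqref{rec}. If $n=2$, then $u_t(0,t)\to2c-2h_T$ by \eqref{graph}. As $u(0,t)$ is positive and tends to $0$, this limit is not positive.
\end{proof}

\section{The blowup at the tip}\label{sec4}

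The expansion \eqref{taylor} suggests that the finger has width $w(t):=c\,d(t)^n$ near its tip. So far we know this only at distances comparable to $d$ from the tip. We now prove it at distances comparable to $w$.

\begin{lemma}\label{width}
Let $t_i\to T$. Move the tip of $\gamma_{t_i}$ to the origin and dilate by $1/w(t_i)$. A subsequence of the fingers, parametrized by arclength, converges locally uniformly to a convex curve, and the tangent angles converge almost everywhere. The limit lies in a horizontal strip of width one, and its two ends are asymptotic to the two sides of the strip.
\end{lemma}

\begin{proof}
Convergence and convexity follow from Proposition~\ref{structure} and Helly's theorem. In the rest of the proof, $d$, $\sigma$ and $w$ denote the values at time $t_i$. Put $t_0=t(2d)$, $\xi=x+d$ and $\Lambda=d^{n/2+1/4}$. By Proposition~\ref{even},
\[
t_i-t_0\leq C\sigma=o(w),\qquad\Lambda^2=o(w),\qquad w\ll\Lambda\ll d,\qquad\Lambda/\sqrt\sigma\geq d^{-1/4}/C.
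\]
Let $l(x)$ be the affine function tangent to $\frac12(f_++f_-)(\cdot,t_0)$ at $x=-d$. Its slope is $o(1)$. Put $\eta=y-l(x)$, so that $|\Box\eta|\leq2h_T$. By Proposition~\ref{smooth}, at time $t_0$ the two sheets have $\eta=\pm w/2+o(w)$ for $|\xi|\leq2\Lambda$.

For $\lambda\in\{\Lambda,2\Lambda\}$ and $t_0\leq t\leq t_i$ let
\[
E_\lambda=2\exp\Big(\frac{2(t-t_0)}\sigma-\frac\lambda{\sqrt\sigma}\Big)\cosh\frac\xi{\sqrt\sigma}.
\]
By \eqref{box} we have $\Box E_\lambda\geq0$. Moreover $E_\lambda\geq1$ for $|\xi|=\lambda$, and $E_\lambda=o(w)$ for $|\xi|\leq\lambda/2$. On the part of the finger with $|\xi|\leq2\Lambda$, the maximum principle gives $|\eta|\leq w/2+o(w)+2h_T(t-t_0)+E_{2\Lambda}$. Thus
\begin{align}\label{outer}
|\eta|\leq w/2+o(w)\qquad\text{for }|\xi|\leq\Lambda,\ t_0\leq t\leq t_i.
\end{align}

Next we bound the speed of the tip from below. Let $\xi_*(t)\leq0$ be its position, and consider the times at which $\xi_*\geq-\Lambda$. The minimum of $\psi=\xi-\eta^2/w$ over the part $\xi\leq\Lambda$ of the finger lies in $[\xi_*-w,\xi_*]$. It is therefore attained at an interior point. There $\xi_s=2\eta\eta_s/w$. Since $\xi_s^2+\eta_s^2=1+o(1)$, \eqref{outer} gives $\eta_s^2\geq\frac12-o(1)$. Hence $\Box\psi=2\eta_s^2/w+O(1)\geq1/(2w)$ at this point. As $\xi_*(t_i)=0$, we conclude that
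\[
\xi_*(t)\leq Y(t):=w-\frac{t_i-t}{2w}.
\]

The function $B=\exp\big((Y(t)-\xi)/4w\big)$ is thus at least $1$ at the tip, and
\[
\Box B\geq\Big(\frac1{8w^2}-\frac1{16w^2}-\frac{h_T}{4w}\Big)B\geq0.
\]
On the part of the upper sheet with $|\xi|\leq\Lambda$ we obtain
\[
w/2-\eta\leq o(w)+2h_T(t-t_0)+2w(B+E_\Lambda),
\]
because this holds at time $t_0$, at $|\xi|=\Lambda$ and at the tip. At time $t_i$ it follows that $\eta\geq w/2-o(w)-3we^{-\xi/4w}$ for $0\leq\xi\leq\Lambda/2$. The same bound holds for $-\eta$ on the lower sheet. Together with \eqref{outer} this proves the lemma.
\end{proof}

We use the theorem of T.~Bourni, M.~Langford and G.~Tinaglia \cite{BLT}: a convex ancient solution of the curve shortening flow is a line, a shrinking circle, an Angenent oval or a grim reaper. Let $\kappa_Q(t)$ be the maximum of $|\kappa|$ on $\gamma_t\cap Q$.

\begin{proposition}\label{tip}
The rescaled curves of Lemma~\ref{width} converge locally smoothly to the grim reaper $x=-\frac1\pi\log\cos\pi y$, and $\kappa_Q\sim\pi/w$.
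\end{proposition}

\begin{proof}
We have $\kappa_Q\to\infty$. By Proposition~\ref{smooth} the maximum is eventually attained where $x\leq-d/2$.

Consider parabolic rescalings about points with $x\leq-d(t_i)/2$ at times $t_i\to T$, with length scales at most $w(t_i)$. Suppose that the rescaled curvature is bounded for $t\leq t_i$. Since $\Box\kappa=\kappa^2(\kappa-h)$, its spatial derivatives are locally bounded as well. The forcing term scales away, and a subsequence converges to a complete ancient curve shortening flow. As $w\ll d$, only the finger contributes to the limit. So the limit has a monotone tangent angle with values in $[0,\pi]$. By \cite{BLT} it is a line or a grim reaper with horizontal axis.

Suppose that $w\kappa_Q$ is unbounded. Choose $t_i\to T$ at which it attains its maximum over the preceding times and tends to infinity. Since $w$ decreases, $\kappa_Q(t)\leq\kappa_Q(t_i)$ for $t\leq t_i$. Rescaling by $\kappa_Q(t_i)$ at the points of maximal curvature gives a grim reaper. So the finger turns by $\pi-o(1)$ along an arc of length $o(w)$. The limit in Lemma~\ref{width} is then a doubly covered ray, which is a contradiction.

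Thus $w\kappa_Q$ is bounded, and we can rescale by $1/w(t_i)$ along any sequence $t_i\to T$. If we center at the tips, Lemma~\ref{width} shows that the limit is the grim reaper of width one. Its maximal curvature is $\pi$. If we center at points of maximal curvature, the limit is not flat, so it is again a grim reaper with horizontal axis. It has a vertical tangent. Hence the tips stay at bounded rescaled distance, and the two limits agree up to translation. This gives $w\kappa_Q\to\pi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main} and Corollary~\ref{gap}]
There is a singular point because the curvature is unbounded. There are finitely many by Propositions~\ref{structure} and~\ref{finite}. The remaining statements of the theorem are Propositions~\ref{smooth}, \ref{even} and~\ref{tip} with $n=2k$.

If some singular point has $k\geq2$, the limit in the corollary is infinite. For $k=1$ the constant in Theorem~\ref{main}(2) is $(\pi/9c)^{1/3}$, and $c\leq2\pi/L_T$.
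\end{proof}

\section{Examples}\label{sec5}

We prove Theorem~\ref{exist}. Let $n=2k$. Choose a smooth embedded arc $\beta$ in the upper half plane from the origin to a point of the negative $x$-axis. We require that it meets the axis only at its endpoints, begins as the graph of $bx^n$ over an interval $x\geq0$ with $b>0$, and ends with a vertical segment. Let $L_*$ be twice its length. If $n=2$, we also require
\begin{align}\label{bcond}
2b<2\pi/L_*.
\end{align}
The coefficient $b$ can be changed by a modification near the origin that changes the length arbitrarily little. So the quotient of the two sides of \eqref{bcond} can be made arbitrarily close to $1$.

Fix $r>0$ such that $\beta\cap[-4r,4r]^2$ is the graph of $bx^n$ over $[0,4r]$, with slope less than $\frac15$. Let $\chi$ be a cutoff function with $\chi=1$ for $x\leq2r$ and $\chi=0$ for $x\geq3r$. Let $\zeta:[0,\infty)\to[0,1]$ be concave and smooth on $(0,\infty)$, with $\zeta(x)=\sqrt x$ near $0$ and $\zeta=1$ on $[2,\infty)$.

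We fix a small $\delta>0$ depending only on $n$, and then take $\rho_0>0$ small. For $a=(a_0,\dots,a_{n-1})\in[-1,1]^n$ we replace the initial part of $\beta$ by the graph of
\begin{align}\label{data}
\zeta\Big(\frac{x+\rho_0}{\rho_0^2}\Big)\,b\Big(x^n+\delta\chi(x)\sum_{j<n}a_j\rho_0^{n-j}x^j\Big),\qquad-\rho_0\leq x\leq4r.
\end{align}
This arc and its mirror image in the $x$-axis form a smooth closed curve of index one, possibly with self-intersections. Its oriented area is bounded below and its length is $L_*+o(1)$. In this section $o(1)$ refers to $\rho_0\to0$, and all constants are independent of $a$ and $\rho_0$.

Let $\gamma^a$ be the corresponding solution of \eqref{flow}, with maximal time $T^a$. It is symmetric. The half that comes from our arc has its endpoints on the axis, with $\vartheta=\frac\pi2$ at the first endpoint $(X(t),0)$ and $\vartheta=\frac{3\pi}2$ at the second. We refer to this half as the arc.

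\begin{lemma}\label{short}
Let $t\leq\rho_0$ and $t<T^a$. The arc lies within distance $o(1)$ of $\beta$. Outside any fixed disc about the origin it is $o(1)$-close to $\beta$ in $C^1$. Its initial part is a graph $f$ over $[X(t),2r]$ with $\theta\geq-o(1)$, and $X$ is increasing. If $T^a\leq\rho_0$, the only singular point is the limit of $(X(t),0)$.
\end{lemma}

\begin{proof}
By the proof of Lemma~\ref{basic}(3), the closed curve stays within $\sqrt{Ct}$ of its initial position. On the arc we have $y\geq-o(1)$, since $|\Box y|\leq h$ and $y=0$ at the endpoints. This gives the first claim.

Extend the tangent angle of $\beta$ to a smooth function $\Psi$ on the plane. For small $\eps>0$ let $\psi\geq0$ be a cutoff function supported in $B_\eps(0)$ and equal to $1$ on $B_{\eps/2}(0)$. By \eqref{box} and the maximum principle,
\[
|\vartheta-\Psi(\gamma)|\leq o(1)+2\psi(\gamma)+C_\eps t
\]
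on the arc. This proves the closeness in $C^1$.

Now apply the maximum principle to $\vartheta$ between the first endpoint and the point over $x=2r$. We get $-o(1)\leq\vartheta<\frac\pi2$ except at that endpoint. So this part is a graph, and $X'=|\kappa|+h>0$. It is also a Lipschitz graph over the diagonal. By \eqref{interior} in rotated coordinates, the curvature stays bounded away from the limit of the first endpoint.
\end{proof}

We use the area under the graph as a clock. While $X<0$ and this area is positive, define $\rho(t)$ and $q(t)\in\R^n$ by
\[
A(t)=\int_{X(t)}^0f\,dx=\frac{b\rho^{n+1}}{n+1},\qquad q_j=\frac{\partial_x^jf(0,t)}{j!\,\delta b\,\rho^{n-j}}\quad(0\leq j<n).
\]
Then $\rho(0)=(1+O(\delta)+o(1))\rho_0$ and $q_j(0)=a_j(\rho_0/\rho(0))^{n-j}$. We write $|q|=\max_j|q_j|$.

\begin{definition}
A time $t_1<T^a$ is \emph{good} if $t_1\leq\rho_0$ and if $A>0$, $X\leq-\rho/2$ and $|q|\leq1$ on $[0,t_1]$.
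\end{definition}

\begin{lemma}\label{good}
At good times the following holds.
\begin{enumerate}
\item We have $-2\leq A'\leq-1$. In particular $t\leq C\rho_0^{n+1}$.
\item We have $|\partial_x^jf|+|\partial_t\partial_x^jf|\leq C_j$ on $[-\rho/4,r]$ for all $j$.
\item If $|q_j|\geq\frac14$, then $|q_j|'>0$.
\item We have $X<-3\rho/4$.
\item On $[X,-\rho/4]$, the function $f$ first increases and then decreases to a value at least $\frac b2(\rho/4)^n$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $A'=\theta(0,t)-\frac\pi2-h\ell$, where $\ell=o(1)$ is the length of the graph over $[X,0]$. So $\rho$ decreases, and $|q_1|\leq1$ gives $\theta(0,t)=o(1)$.

(2) For good times $t\leq t_1$, (1) gives $t_1-t\leq A(t)\leq C\rho(t)^3$. In particular $\int_0^{t_1}\rho^{-2}\,dt=o(1)$. The function $\varphi=(-x/\rho-\frac38)_+^3$ is nondecreasing in $t$. On $[-\rho/2,2r]$ it satisfies $|\varphi_x|+|\varphi_{xx}|\leq C\rho^{-2}$. The maximum principle for \eqref{graph} on this interval gives
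\[
\theta\leq\tfrac14+8^3\pi\varphi+C\int_0^t\rho^{-2}.
\]
Hence $|\theta|\leq\frac12$ on $[-3\rho/8,2r]$. On this interval all derivatives of the initial values are uniformly bounded. For $x\in[-\rho(t_1)/4,r]$, estimate \eqref{interior} with radius $\rho(t)/8$ yields $|\partial_x^j\theta(x,t)|\leq C_j(t_1-t)^{-j/3}$. Lemma~\ref{bootstrap} proves (2).

As a consequence, $\partial_x^nf(0,t)=n!\,b+o(1)$, and
\begin{align}\label{profile}
\frac{f(\rho\xi,t)}{b\rho^n}=\xi^n+\delta\sum_{j<n}q_j\xi^j+o(1)\qquad\text{in }C^1\big([-\tfrac14,\tfrac14]\big).
\end{align}

(3) By (2), $q_j'=-(n-j)q_j\rho'/\rho+O(\rho^{-n})$. By (1), $-\rho'/\rho\geq\rho^{-n-1}/C$.

(4) Suppose that $X(t)\geq-3\rho(t)/4$. Let $t'$ be the time with $\rho(t')=4\rho(t)$, or $t'=0$ if there is none. By \eqref{profile} in the first case and \eqref{data} in the second,
\[
f(x,t')\leq bx^n+(C_n\delta+o(1))\,b\rho(t)^n\qquad\text{on }[X(t),0].
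\]
As in Lemma~\ref{area}, the integral of $f$ over this fixed interval grows at rate at most $o(1)$. Also $t-t'\leq A(t')\leq4^{n+1}A(t)$. Therefore
\[
A(t)\leq\big((3/4)^{n+1}+C_n\delta+o(1)\big)A(t),
\]
which is false for small $\delta$ and $\rho_0$.

(5) By \eqref{profile}, at $x=-\rho/4$ we have $f\geq\frac b2(\rho/4)^n$ and $\theta<0$. At $x=X$ we have $\theta=\frac\pi2$. At time $0$, the function $\log f$ is strictly concave between these points if $\delta$ is small, so $\theta$ has one simple zero. By the Sturmian theorem it has exactly one zero at all good times.
\end{proof}

\begin{lemma}\label{noearly}
If all $t<T^a$ are good, then $\rho\to0$ as $t\to T^a$.
\end{lemma}

\begin{proof}
Suppose that $\rho$ has a positive limit, and let $z=(X_T,0)$ be the singular point. By Lemma~\ref{good}(4) and (5), the curves are embedded near $z$. So case (b) of Proposition~\ref{structure} applies at $z$, and $\Gamma$ is tangent there to a single ray. By symmetry this ray is horizontal. It points to the right because $X$ is increasing. Thus the two sheets are $\pm f$.

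By \eqref{mingap}, there is $x_*$ with $|x_*-X_T|\leq4\sqrt\sigma$ and $f(x_*,t)\leq C\sigma$. By Lemma~\ref{good}(5), for $t$ close to $T^a$ the point $x_*$ lies where $f$ is increasing. So $f\leq C\sigma$ to the left of $x_*$. By \eqref{cone}, $f/\sqrt\sigma\to0$ on $|x-X_T|\leq4\sqrt\sigma$. The area of the finger at $z$, divided by $\sigma$, therefore tends to $0$. This contradicts Lemma~\ref{area}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{exist}]
By Lemmas~\ref{good} and~\ref{noearly} there are two possibilities for each $a$. Either there is a first time $t_a$ with $|q|\geq\frac12$, and $t_a$ is zero or good. Or the good times form an interval $[0,T_*)$ on which $|q|<\frac12$, and $\rho\to0$ as $t\to T_*$.

Assume that the first possibility holds for all $a$. By Lemma~\ref{good}(3) and continuous dependence on the data, $t_a$ is continuous in $a$. So $a\mapsto q(t_a)$ is a continuous map $[-1,1]^n\to\R^n\setminus\{0\}$. On the face $a_j=\pm1$ we have $t_a=0$ and $\pm q_j>0$. This contradicts the Poincar\'e--Miranda theorem. We fix $a$ for which the second possibility holds, and put $\sigma=T_*-t$.

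We show that $\gamma^a$ is embedded on $[0,T_*)$. For $j<n$, the derivative $\partial_x^jf(0,t)$ tends to $0$, so it is $O(\sigma)$ by Lemma~\ref{good}(2). We have $h\geq2\pi/L_*-o(1)$. Moreover $f_{xx}(0,t)$ equals $2b+o(1)$ if $n=2$ and $o(1)$ if $n>2$. By \eqref{graph} and \eqref{bcond}, $f_t(0,t)\leq-\mu$ for some $\mu>0$ independent of $\rho_0$. Thus $f(0,t)\geq\mu\sigma$, and Taylor's formula gives
\[
f(x,t)\geq(\mu-C|x|)\,\sigma+(b/2-C|x|)\,x^n\qquad\text{on }[-\rho/4,r].
\]
So $f>0$ on $[-\rho/4,r']$ for some $r'>0$ independent of $\rho_0$. Lemma~\ref{good}(5) covers $(X,-\rho/4]$, and Lemma~\ref{short} covers the rest of the arc. Hence the arc is embedded and lies above the axis except for its endpoints.

Next, $X\to0$ as $t\to T_*$. Otherwise the limit of $f$ would be positive just to the right of $\lim X<0$. This is clear if $T_*<T^a$, and it follows from Theorem~\ref{main} if $T_*=T^a$. It contradicts $A\to0$. So the tangent turns by almost $\frac\pi2$ along the graph over $[X,0]$, whose length tends to $0$. Therefore $T_*=T^a$, and the origin is the only singular point.

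The limit sheets differ by $cx^n+O(x^{n+1})$ with $c=2b+o(1)$, so the order is $n$. By Lemma~\ref{short}, $L_T=L_*+o(1)$. For $n=2$ we can thus make $cL_T/2\pi$ arbitrarily close to $1$. This shows that Corollary~\ref{gap} is optimal.
\end{proof}

\section{Generic initial curves}\label{sec6}

At a singular point, the gap between the sheets closes at the moment when the tip arrives. We destroy this coincidence by pushing the curve outward. Let $E_t$ be the open region enclosed by $\gamma_t$. Quantities that belong to a second solution carry a tilde.

\begin{lemma}\label{control}
Let $\gamma$ be an embedded solution, $0<t_1<T$ and $\eta\in(0,1)$. For small $\eps>0$ there are nonempty open sets of initial curves, converging to $\gamma_0$ as $\eps\to0$, whose solutions exist beyond $t_1$ and satisfy
\[
E_{t_1}\subset\tilde E_{t_1},\qquad\dist(\gamma_{t_1},\tilde\gamma_{t_1})>(1-\eta)\eps,\qquad|\tilde E_{t_1}|-|E_{t_1}|<(1+\eta)\eps L(t_1).
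\]
\end{lemma}

\begin{proof}
The outer normal component $v$ of a variation of solutions satisfies
\[
\Box v=\kappa^2v-\frac{2\pi}{L^2}\int\kappa v\,ds.
\]
It suffices to find smooth initial values for which $|v(t_1)-1|<\eta/2$. We use the duality argument for approximate controllability. The backward uniqueness theorem \cite{LM,Ghidaglia} states that a smooth function on $\Sph\times[0,t']$ with $\|\varphi_t-a\varphi_{pp}\|_{L^2}\leq C\|\varphi\|_{H^1}$, where $a>0$ is smooth, vanishes if it vanishes at time $t'$. It applies to the time-reversed adjoint of our equation. Hence $v(0)\mapsto v(t')$ has dense range in $L^2$.

Choose $t'<t_1$ so close to $t_1$ that the solution with value $1$ at $t'$ is within $\eta/4$ of $1$ at $t_1$. Then approximate $1$ in $L^2$ at time $t'$. The evolution from $t'$ to $t_1$ is bounded from $L^2$ to $C^0$, and the claim follows.
\end{proof}

For an embedded solution with $T<\infty$, let $\Omega$ be the set of points off $\Gamma$ that lie outside $\gamma_t$ for all $t$ close to $T$. The exterior domains converge to $\Omega$ in measure.

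\begin{lemma}\label{uniform}
Let $z$ be a singular point of order $n$. There is an integer $N$ such that:
\begin{enumerate}
\item For each $t<T$, every point of $\gamma_t$ is touched by a disc in $E_t$ of radius $\sigma^{1-1/N}/N$.
\item The set $\Omega\cap B_{1/N}(z)$ lies in a quadrant with vertex $z$, and $|\Omega\cap B_R(z)|\leq NR^{n+1}$ for $R\leq1/N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (2) follows from Theorem~\ref{main}(1). The largest radius allowed in (1) is the minimum of $1/\max\kappa$ and half the length of the shortest chord in $E_t$ that is normal at both ends. The first quantity is controlled by Theorem~\ref{main}(2).

The second is bounded below. Otherwise a sequence of such chords would shrink to a point of $\Gamma$ as $t\to T$. Near that point the gap between two sheets is exterior, so both ends of a chord would lie on the same sheet. But by Proposition~\ref{structure} no two tangents of one sheet are opposite.
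\end{proof}

\begin{proof}[Proof of Theorem~\ref{generic}]
The second statement follows from \cite{NN}. Let $\mathcal B$ be the set in the first statement. For each member of $\mathcal B$ choose $z$, $n$ and $N$ as in Lemma~\ref{uniform}. For $V$ in a countable base of $\R^2\times\R$, let $\mathcal B_{n,N,V}$ consist of the members with these values of $n$ and $N$ and with $(z,T)\in V$.

For any set, the points that are not interior to its closure form a nowhere dense subset. Suppose that $\mathcal B$ is not meagre. Then there is $\gamma_0\in\mathcal B$, with data $z,n,N,T$, such that $\mathcal B_{n,N,V}$ is dense in a neighborhood of $\gamma_0$ for every $V\ni(z,T)$. We use the coordinates of Theorem~\ref{main} at $z$.

We choose a small $\eta>0$, then $t_1$ close to $T$ and $V$ small, and finally a small $\eps$. Let $\tilde\gamma_0\in\mathcal B_{n,N,V}$ be as in Lemma~\ref{control}. Steps 1 and 2 concern the times $t_1\leq t<\min(T,\tilde T)$.

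\emph{Step 1: the curves stay apart.} As long as they are disjoint, $E_t\subset\tilde E_t$, and area preservation gives
\begin{align}\label{total}
|\tilde E_t\setminus E_t|\leq(1+2\eta)\eps L_T.
\end{align}
Let $R=(\tilde T-t)^{1-1/N}/N$, and let $g$ be the distance to $\tilde\gamma_t$ in $\tilde E_t$. By Lemma~\ref{uniform}(1), the field $-(1-2g/R)_+Dg$ is Lipschitz and has divergence at most $4/R$. It has length at most $1$ and equals the outer normal on $\tilde\gamma_t$. The divergence theorem gives $\tilde L-L\leq4|\tilde E_t\setminus E_t|/R$. Hence
\[
h-\tilde h\leq C\eps(\tilde T-t)^{-1+1/N}.
\]
At a closest pair of points we have $\tilde\kappa\leq\kappa$, so the distance of the two curves has derivative at least $\tilde h-h$ almost everywhere. The bound on $h-\tilde h$ is integrable, and $\tilde T-t_1$ is small. It follows that
\begin{align}\label{apart}
\dist(\gamma_t,\tilde\gamma_t)\geq(1-2\eta)\eps.
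\end{align}

\emph{Step 2: little area is left near $z$.} By Proposition~\ref{finite} and Lemma~\ref{basic}(2), $\Gamma$ contains finitely many disjoint compact arcs of points with one sheet, of total length at least $(1-\eta)L_T$. Along them $\gamma_t$ converges smoothly. By \eqref{apart}, the outer collars of width $(1-2\eta)\eps$ over the corresponding arcs of $\gamma_t$ lie in $\tilde E_t\setminus E_t$. Their area is at least $(1-4\eta)\eps L_T$. They avoid a disc $D$ about $z$ that depends only on $\gamma$ and $\eta$. By \eqref{total},
\begin{align}\label{little}
|(\tilde E_t\setminus E_t)\cap D|\leq6\eta\eps L_T.
\end{align}

\emph{Step 3: $\tilde T$ is definitely smaller than $T$.} By \eqref{taylor}, $u(0,t)\leq C_1\sigma$. Let $t_2=T-\eps/(2C_1)$, and suppose that $\tilde T>t_2$. By \eqref{apart}, at time $t_2$ the finger of $\gamma$ and the segment that closes it at $x=0$ lie in $\tilde E_{t_2}$. So does the region they bound. Its area is $(\pi+o(1))\eps/(2C_1)$, which contradicts \eqref{little} for small $\eta$. Thus $\tilde T\leq t_2$, and $d=d(\tilde T)$ satisfies $d^{n+1}\geq\eps/C$.

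\emph{Step 4: $\tilde\gamma$ cannot be singular that early.} Let $G$ be the gap between the sheets of $\gamma$ at time $\tilde T$, and let $G[x_1,x_2]$ be its part over $[x_1,x_2]$. By \eqref{apart}, the point $\tilde z=(\tilde x,\tilde y)$ lies in $G$. Letting $t\to\tilde T$ in \eqref{total} and \eqref{little} gives
\[
|G\setminus\tilde\Omega|\leq C\eps,\qquad|(G\setminus\tilde\Omega)\cap D|\leq6\eta\eps L_T.
\]
We show that the last area is at least $d^{n+1}/C$, with $C$ independent of $\eta$. By Step 3 this is a contradiction for small $\eta$.

Suppose first that $\tilde x\leq-d/2$, and let $0<\lambda\leq\frac18$. By \eqref{cone}, the set $G[\tilde x+\lambda d,\tilde x+2\lambda d]$ lies in $B_{3\lambda d}(\tilde z)$. By \eqref{taylor}, its area is at least $\frac c24^{-n}\lambda d^{n+1}$. By Lemma~\ref{uniform}(2), at most $N(3\lambda d)^{n+1}$ of this area belongs to $\tilde\Omega$. A small $\lambda=\lambda(c,n,N)$ gives the claim.

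Suppose now that $\tilde x>-d/2$. Fix a small $R<1/(4N)$, independently of $\eta$. The area of $G[R,2R]$ is bounded below, so this set meets $\tilde\Omega$. Seen from $\tilde z$, it lies within the angle $\frac\pi8$ of the direction $e_1$. By \eqref{cone}, the set $G[-\frac78d,-\frac34d]$ lies within the angle $\frac\pi8$ of $-e_1$. The quadrant condition in Lemma~\ref{uniform}(2) shows that this second set is disjoint from $\tilde\Omega$. Its area is at least $d^{n+1}/C$.
\end{proof}

\section{The free boundary problem at a straight line}\label{sec7}

Let $\Sigma$ be the $x$-axis. As in \cite{MB18}, consider arcs that meet $\Sigma$ perpendicularly at both endpoints and move with normal speed $\kappa-\frac1L\int\kappa\,ds$. Reflection at $\Sigma$ identifies these solutions with symmetric closed solutions of the APCSF, see \cite[Section~4]{MB18}.

\begin{corollary}\label{line}
Consider a solution with free boundary on a line and with $T<\infty$. Assume that the arcs are embedded and meet the line only at their endpoints. Then there are finitely many singular points, and Theorem~\ref{main} describes those off the line. At a singular point on the line, the same statements hold with $f_-=-f_+$. The tip is then an endpoint of the arc, and the blowup is half a grim reaper.
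\end{corollary}

\begin{proof}
The reflected curves are embedded. With the positive orientation they solve \eqref{flow}, so Theorem~\ref{main} applies. At a singular point on the line, the tangent ray of the cusp and the tip are invariant under the reflection. So both lie on the line, and the reflection exchanges the two sheets.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{free}]
For a line, take the upper half of the solution from Section~\ref{sec5} and apply Corollary~\ref{line}. If $\Sigma$ is closed and contains a segment, scale this solution down parabolically until its length is less than $d_\Sigma$ and the paths of both endpoints fit in the segment. Place it on the outer side of the segment. By convexity, the open half plane that contains the arcs is disjoint from $\Sigma$ and from the domain that $\Sigma$ bounds. So the arcs solve the free boundary problem on $\Sigma$ and have the stated properties.
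\end{proof}

\end{document}
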